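\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thm-restate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\emp}{\Lambda}

\title{\Large Deterministic Approximation of Width-Four Branching Programs\\ with Nearly Polynomially Many Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A function $f:\zo^n\to\zo$ is computed by an unknown ordered branching program of width four. How many values of $f$ must a deterministic algorithm inspect to estimate the fraction of accepted inputs to within $\pm\eps$? Nisan's generator (Combinatorica 1992) gives an explicit algorithm with $n^{O(\log n)}$ queries at constant error. Nearly polynomial bounds were known only up to width three.

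We give an algorithm for width four whose query complexity and running time are $n^{O((\log\log n)^3+\log(1/\eps))}$ for every $\eps\geq 1/n$. For width three we obtain $n^{O((\log\log n)^3)}$ even at error $1/\poly(n)$, where the weighted generator of Chen, Hoza, Lyu, Tal and Wu (FOCS 2023) gives $\exp(\tO(\log^{3/2}n))$. At constant error, our algorithm for width three runs in polynomial time. All of these algorithms output a program of the same width that agrees with $f$ on a $1-\eps$ fraction of inputs.

In terms of pseudorandomness, these are ``deterministic samplers''. They come from a reduction of two-sided to one-sided derandomization that keeps the width so small that we can construct the required hitting sets unconditionally. Our samplers are adaptive, and they do not give a pseudorandom generator for width four.
\end{abstract}

\section{Introduction}

Suppose a machine with four states reads $n$ bits from left to right, using a possibly different transition rule at each step, and then accepts or rejects. We may run the machine on inputs of our choice, but we cannot look inside it. We wish to estimate the probability that it accepts a random input. With randomness, $O(1/\eps^2)$ runs give error $\eps$. Without randomness, the problem is an instance of the black-box derandomization of small space, and four is the smallest number of states for which no nearly polynomial algorithm was known.

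We give such an algorithm. It builds a model of the machine and tests the model on strings assembled from hitting sets, adding a state whenever a test fails. The main point is that a substantial error in the model always leaves evidence that a machine with only \emph{two} live states could recognize. Below we describe the setting and state the results in terms of branching programs and deterministic samplers.

\subsection{Ordered Branching Programs}

We write $U$ for a uniformly random string and $\E[f]$ for $\E[f(U)]$. Logarithms are in base two. Throughout, $n\geq4$ and error parameters lie in $(0,1/2]$.

\begin{definition}
A \textbf{partial program} of \textbf{length} $n$ and \textbf{width} $w$ has layers of states $V_0,\ldots,V_n$, each of size at most $w$, where $V_0$ consists of the start state. For each $v\in V_{i-1}$ and $\sigma\in\zo$, at most one edge labelled $\sigma$ leads from $v$ to $V_i$. On input $x$, the program follows the edge labelled $x_i$ at step $i$, and rejects if that edge is \textbf{missing}. It accepts if it reaches a designated subset of $V_n$. An \textbf{(ordered branching) program} is a partial program with no missing edges.
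\end{definition}

We identify a program with the Boolean function it computes. Given its description, dynamic programming finds its acceptance probability. The difficulty lies in having only oracle access, a setting formalized by Cheng and Hoza~\cite{CH}.

\begin{definition}
A \textbf{deterministic $\eps$-sampler} for a class $\mathcal F$ is a deterministic algorithm that queries an unknown $f\in\mathcal F$, possibly adaptively, and returns a number within $\eps$ of $\E[f]$.
\end{definition}

\begin{definition}
A list $G$ of $n$-bit strings \textbf{$\eps$-fools} $\mathcal F$ if the average of each $f\in\mathcal F$ over $G$ is within $\eps$ of $\E[f]$. We call such a list a \textbf{pseudorandom generator (PRG)} with \textbf{seed length} $\log|G|$. A set $H\subseteq\zo^n$ is an \textbf{$\eps$-hitter} for $\mathcal F$ if each $f\in\mathcal F$ with $\E[f]\geq\eps$ accepts a member of $H$. A list or set is \textbf{explicit} if it can be constructed in time polynomial in $n$ and the stated bound on its size.
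\end{definition}

A PRG gives a sampler by averaging. So does a weighted PRG (WPRG), which takes a fixed linear combination of the queried values. A sampler in turn gives a hitter, and consequently needs $(n/\eps)^{\Omega(1)}$ queries already at width two, for $2^{-n}\leq\eps<1/8$; see~\cite[Proposition 2.1 and Appendix A]{PV}. For constant width, a random list of size $\poly(n/\eps)$ is a PRG. The challenge is to approach this bound explicitly.

Nisan's generator~\cite{Nisan} has seed length $O(\log n\log(n/\eps))$ for every constant width. At width two, small-bias spaces achieve the optimal $O(\log(n/\eps))$, as shown by Saks and Zuckerman (see~\cite{BDVY}). At width three, \v{S}\'ima and \v{Z}\'ak~\cite{SZ} constructed polynomial-size hitters for thresholds close to one. Gopalan, Meka, Reingold, Trevisan and Vadhan~\cite{GMRTV} constructed hitters of size $\exp(\tO(\log(n/\eps)))$ for all thresholds.

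Two-sided results for width three came later and depend more heavily on the error. Meka, Reingold and Tal~\cite{MRT} gave a PRG with seed length $\tO(\log(n/\eps))+O(\log n\log(1/\eps))$. Chen, Hoza, Lyu, Tal and Wu~\cite{CHLTW} gave a WPRG with seed length $\tO(\log n\sqrt{\log(1/\eps)}+\log(1/\eps))$.

For width four, Doron and Hoza~\cite{DH} noted in 2025 that no explicit PRG, WPRG or hitter with seed length $o(\log^2 n)$ was known. They showed that better low-error PRGs for permutation programs of width six would give better hitters for width four. Even an optimal hitter for width four was not known to give a sampler. The reductions of Cheng and Hoza~\cite{CH} and of Pyne, Raz and Zhan~\cite{PRZ} both require hitters for programs wider than the one being estimated.

\subsection{Our Contribution}

Our main theorem gives two-sided black-box derandomization of width four, and of width three at small error, in nearly polynomial time.

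\begin{restatable}{theorem}{mainthm}\label{thm:main}
Let $L=\log(n/\eps)$. There are deterministic $\eps$-samplers for programs of length $n$ whose query complexity and running time are
\begin{enumerate}
\item $\exp(O(L\log^3L+L\log(1/\eps)))$ for width four, and
\item $\exp(O(\min\{L\log^3L,\ L\log(1/\eps)\}))$ for width three.
\end{enumerate}
Each sampler also outputs a program $h$, obeying the same width bound, with $\Pr[h(U)\neq f(U)]\leq\eps$.
\end{restatable}

The exponent for width four is optimal up to a factor of $O((\log\log n)^3)$ whenever $\eps\geq1/\poly(\log n)$, and it is $o(\log^2n)$ whenever $\eps=n^{-o(1)}$. The exponent for width three is optimal up to a factor of $O(\log^3L)$ throughout the range of the lower bound, and up to a constant factor at constant error.

The theorem rests on the following reduction, which holds for every width.

\begin{restatable}{theorem}{redthm}\label{thm:reduction}
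Let $w\geq3$ and $c=\lfloor(w-1)^2/4\rfloor$. Let $H\subseteq\zo^n$ be an $(\eps/2)$-hitter for programs of width $w$, and let $G\subseteq\zo^n$ be an $\eps/(2wn^3)$-hitter for partial programs of width $c$. Given $H$, $G$ and oracle access to a program $f$ of width $w$, a deterministic algorithm running in time $\poly(nw)\cdot|H|\cdot|G|^2$ outputs a program $h$ of width $w$ with $\Pr[h(U)\neq f(U)]\leq\eps$.
\end{restatable}

The hitter $H$ has the original width and essentially the original threshold. Only $G$ needs a polynomially small threshold, and for $w=3$ and $w=4$ it only has to handle widths $c=1$ and $c=2$.

The table compares explicit two-sided derandomizations for $\eps\geq1/n$.

\begin{center}
\begin{tabular}{c|c|c|c}
Width & Object & Logarithm of query complexity & Reference\\\hline
$O(1)$ & PRG & $O(\log^2n)$ & \cite{Nisan}\\
$4$ & Sampler & $\tO(\log n)+O(\log n\log(1/\eps))$ & Theorem~\ref{thm:main}\\\hline
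$3$ & PRG & $\tO(\log n)+O(\log n\log(1/\eps))$ & \cite{MRT}\\
$3$ & WPRG & $\tO(\log n\sqrt{\log(1/\eps)})$ & \cite{CHLTW}\\
$3$ & Sampler & $\min\{\tO(\log n),\,O(\log n\log(1/\eps))\}$ & Theorem~\ref{thm:main}
\end{tabular}
\end{center}

Unlike the generators in the table, our samplers choose their queries adaptively, and we do not claim that they run in small space. For width four at error $1/\poly(n)$, our bound is no better than Nisan's.

\subsection{Proof Overview}

\paragraph{From hitters to a model.}
We maintain a hypothesis $h$ using Angluin's observation tables~\cite{Angluin} and the update rule of Rivest and Schapire~\cite{RS}. Such methods were adapted to ordered branching programs by Gavald\`a and Guijarro~\cite{GG}. They require a source of counterexamples, which we must supply deterministically. As in earlier samplers~\cite{CH,PV}, we probe states by concatenating prefixes with strings from a hitter.

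Each state of $h$ represents a distinct state of $f$. Run the two programs together. They can disagree only after $f$ passes through states that are not represented. If $h$ has $k$ states in a layer, then there are at most $(w-k)k$ joint states of this kind. We show that, after moving to a suitable starting point, one of the $k$ partners of every unrepresented state can be discarded while a disagreement still has noticeable probability. This leaves $(w-k)(k-1)$ joint states, which is at most two when $w=4$.

The argument needs $k\geq2$ in order to reach the starting point. A layer with $k=1$ makes $h$ forget everything before it, so we handle all such layers by using $H$ once, at the last of them.

\paragraph{The two hitters.}
To obtain $G$, we construct a low-error PRG for partial programs of width two. Such a program splits into chains of states, and it rejects when the input follows a chain to a missing edge. After $O(\log\log n)$ rounds of the restrictions of Forbes and Kelley~\cite{FK}, only $O(\log n)$ chains can still cause rejection. A small-bias space then suffices.

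To obtain $H$, we assemble an accepting path of a width-four program from $O(\log(1/\eps))$ pieces. For each piece we set aside two states per layer, so that it is enough to fool partial programs of width two.

\subsection{Organization}

Section~\ref{sec:learn} proves Theorem~\ref{thm:reduction}. Section~\ref{sec:prg} constructs the generator for partial programs of width two, and Section~\ref{sec:hit} constructs the hitter $H$. Section~\ref{sec:together} deduces Theorem~\ref{thm:main}. Two elementary estimates are proved in Appendix~\ref{app}.

\section{Hitters Imply Learners}\label{sec:learn}

We begin with two notions that are also used in Section~\ref{sec:hit}. A \textbf{piece} of a set of strings is a possibly empty prefix of one of its members.

\begin{definition}
In a partial program, a \textbf{corridor of width $c$} consists of a state $u\in V_i$, a set of targets in a later layer $V_j$, and at most $c$ permitted states in each layer strictly between them. A string in $\zo^{j-i}$ \textbf{traverses} the corridor if it leads from $u$ to a target through permitted states.
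\end{definition}

Merging the targets shows that the traversing strings are recognized by a partial program of width $c$. We can pad that program to length $n$ with steps that ignore their input. Hence a corridor traversed with probability at least $\delta$ is traversed by a piece of any $\delta$-hitter for partial programs of width $c$.

For the rest of this section, fix $f$, $H$ and $G$ as in Theorem~\ref{thm:reduction}. For $x\in\zo^i$, put $f_x(y)=f(xy)$. For each $i$ there are at most $w$ distinct functions $f_x$, and we regard them as the states of $f$ in layer $i$. If $u=f_x$, we write $u\sigma=f_{x\sigma}$. Let $\emp$ denote the empty string.

\begin{definition}
A \textbf{table} consists of sets $P_i\subseteq\zo^i$ and $T_i\subseteq\zo^{n-i}$ for $0\leq i\leq n$, with $P_0=T_n=\{\emp\}$. The \textbf{row} of $x\in\zo^i$ is $(f(xy))_{y\in T_i}$. We require the members of $P_i$ to have distinct rows. The table is \textbf{closed} if, for all $i<n$, $p\in P_i$ and $\sigma\in\zo$, some $p'\in P_{i+1}$ has the same row as $p\sigma$.

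The \textbf{hypothesis} $h$ of a closed table has layers $P_i$ and an edge labelled $\sigma$ from each $p$ to the corresponding $p'$. A state $p\in P_n$ accepts if $f(p)=1$. We write $h_p$ for the function computed from state $p$.
\end{definition}

Strings with distinct rows reach distinct states of $f$, so $|P_i|\leq w$. Any table can be closed in one pass from left to right, by adding $p\sigma$ to $P_{i+1}$ whenever its row is new. A \textbf{counterexample} is a pair $(p,z)$ with $p\in P_i$ for some $i$ and $f(pz)\neq h_p(z)$. We recall how a counterexample enlarges the table.

\begin{lemma}[After Rivest and Schapire~\cite{RS}]\label{lem:update}
Given a closed table and a counterexample, we can use $O(n)$ queries to obtain a table with one more string in each of $P_j$ and $T_j$, for some $j\geq1$.
\end{lemma}
\begin{proof}
Let $p=p_i,\ldots,p_n$ be the states that $h$ visits on $z$, and let $y_j$ be the unread part of $z$ at layer $j$. Then $f(p_iy_i)=f(pz)$ and $f(p_ny_n)=h_p(z)$. So for some $j>i$ we have $f(p_{j-1}\sigma y_j)\neq f(p_jy_j)$, where $\sigma$ is the bit read at step $j$. Add $y_j$ to $T_j$ and $p_{j-1}\sigma$ to $P_j$. The new suffix separates the new string from $p_j$. The old suffixes separate it from the other members of $P_j$, because on those suffixes it agrees with $p_j$.
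\end{proof}

We next specify where to look for counterexamples. Given a closed table, let $t$ be the last layer with $|P_t|=1$. Define sets $X_i$ of \textbf{sources}, and a hypothesis state $r(x)$ for each source, as follows.
\begin{itemize}
\item For $i>t$, let $X_i=P_i$ and $r(x)=x$.
\item Let $X_t$ consist of $P_t$ and the length-$t$ prefixes of members of $H$. For $x\in X_t$, let $r(x)$ be the unique member of $P_t$.
\end{itemize}
The table \textbf{passes} if
\begin{equation}\label{eq:test}
f(xzy)=h_{r(x)}(zy)
\end{equation}
for every source $x$, every concatenation $z$ of two pieces of $G$ with $|xz|\leq n$, and every $y\in T_{|xz|}$.

A violation of~\eqref{eq:test} gives a counterexample. If $x\in P_{|x|}$, it is $(x,zy)$. Otherwise it is $(\emp,xzy)$, since every computation of $h$ goes through the only state of $P_t$.

To analyze a table that passes, we run $f$ and $h$ on the same input. The resulting product program has pairs $(u,p)$ as its states. A state $u$ of $f$ in layer $j$ is \textbf{known} if $u=f_{p'}$ for some $p'\in P_j$, and \textbf{hidden} otherwise. A pair $(u,p)$ is
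\begin{itemize}
\item \textbf{matched} if $u=f_p$,
\item \textbf{exposed} if $u$ is known and $u\neq f_p$, and
\item \textbf{hidden} if $u$ is hidden.
\end{itemize}
Every layer after $t$ has at most $w-2$ hidden states. If $t<n$, then layer $n$ has none, since both constant functions are known there.

For a source $x\in X_i$ with $i<n$, start a uniformly random walk at the pair $(f_x,r(x))$. Let $\beta(x)$ be the probability that the first non-hidden pair after layer $i$ is exposed. The next lemma is the core of the reduction.

\begin{lemma}\label{lem:expose}
If $\beta(x)\geq\eps/(2n)$, then some concatenation of two pieces of $G$ leads from $(f_x,r(x))$ to an exposed pair.
\end{lemma}
\begin{proof}
Write $\beta=\beta(x)$ and $u_0=f_x$. For a pair in a layer after $i$, let $\phi(u,p)$ be the probability that the first non-hidden pair on a random walk from $(u,p)$, counting $(u,p)$ itself, is exposed. Thus $\phi$ is $0$ at matched pairs and $1$ at exposed pairs. At a hidden pair, it is the average of its values at the two successors. In these layers, define
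\[
m(u)=\min_p\phi(u,p).
\]
Then $m(u)=0$ for known $u$. In layer $i$, set $\phi(u_0,r(x))=m(u_0)=\beta$, which is again the average of $\phi$ over the two successors. If $u$ is $u_0$ or a later hidden state, it follows that
\[
\Delta(u):=m(u)-\tfrac12\big(m(u0)+m(u1)\big)\in[0,1].
\]

We first choose a state at which $m$ drops. Let $\pi(u)$ be the probability that a walk in $f$ from $u_0$ reaches $u$ with all intermediate states hidden, where $\pi(u_0)=1$. Stop this walk at its first known state after layer $i$. The value of $m$ starts at $\beta$ and ends at $0$, so telescoping gives
\[
\sum_u\pi(u)\Delta(u)=\beta,
\]
where $u$ ranges over $u_0$ and the later hidden states. There are at most $wn$ terms. Hence some $u$ has both $\pi(u)\geq\beta/(wn)$ and $\Delta(u)\geq\beta/(wn)$.

If $u\neq u_0$, the hidden states form a corridor from $u_0$ to $u$ of width $w-2\leq c$, and a piece of $G$ traverses it. If $u=u_0$, take the empty piece. In either case, the first piece brings us to a pair $(u,p)$. We have no control over $p$, but we know that $\phi(u,p)\geq m(u)$.

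Now put $\psi=\phi-m$, and walk randomly from $(u,p)$. After one step, the expectation of $\psi$ is
\[
\phi(u,p)-\tfrac12\big(m(u0)+m(u1)\big)\geq\Delta(u).
\]
A step from a hidden pair does not decrease $\psi$ in expectation, because $\Delta\geq0$. Stop at the first pair after $(u,p)$ that is exposed or has $\psi=0$. Matched pairs have $\psi=0$, so the walk stops by layer $n$ and all intermediate pairs are hidden. Exposed pairs have $\psi=1$. Therefore the walk stops at an exposed pair with probability at least $\Delta(u)$. For some particular layer, it stops at an exposed pair in that layer with probability at least
\[
\frac{\Delta(u)}{n}\geq\frac{\beta}{wn^2}\geq\frac{\eps}{2wn^3}.
\]

This event is the traversal of a corridor in the product program, whose permitted states are the hidden pairs with $\psi>0$. Consider a layer in which $h$ has $k$ states. It has at most $w-k$ hidden states. By the definition of $m$, each of them has a partner for which $\psi=0$. So the number of permitted pairs is at most $(w-k)(k-1)\leq c$, and a second piece of $G$ traverses the corridor.
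\end{proof}

\begin{lemma}\label{lem:sound}
If a closed table passes, then its hypothesis satisfies $\Pr[h(U)\neq f(U)]\leq\eps$.
\end{lemma}
\begin{proof}
If $t=n$, then $h$ is constant, and~\eqref{eq:test} says that $f$ agrees with it on $H$. The indicator of $f\neq h$ is then a program of width $w$ that $H$ misses, so its expectation is below $\eps/2$. Assume from now on that $t<n$.

We claim that $\beta(x)<\eps/(2n)$ for every source $x$ of length less than $n$. Otherwise, Lemma~\ref{lem:expose} gives a concatenation $z$ of two pieces leading to a pair $(f_{p'},p)$, where $p\neq p'$ lie in $P_j$ for some $j>t$. Choose $y\in T_j$ with $f(p'y)\neq f(py)$. Apply~\eqref{eq:test} first to the source $x$, and then to the source $p$ with two empty pieces. This gives the contradiction
\[
f(p'y)=f(xzy)=h_{r(x)}(zy)=h_p(y)=f(py).
\]

Call an input \emph{covered} if the state it reaches in layer $t$ of $f$ equals $f_x$ for some $x\in X_t$. The inputs that are not covered are recognized by a program of width $w$, and none belongs to $H$. They therefore have probability less than $\eps/2$.

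Suppose that $f$ and $h$ disagree on a covered input. Its pair in layer $n$ is exposed. Consider its first exposed pair after layer $t$. Let $i$ be the last earlier layer after $t$ in which its pair is matched, and let $i=t$ if there is none. The pair in layer $i$ is $(f_x,r(x))$ for some $x\in X_i$, and the next non-hidden pair is exposed. For each fixed $i$, the claim bounds the probability of this event by $\eps/(2n)$. Summing over $i$ and adding the inputs that are not covered gives the lemma.
\end{proof}

We can now prove the reduction.

\redthm*
\begin{proof}
Start with $P_0=T_n=\{\emp\}$ and all other sets empty, and close the table. While the table does not pass, apply Lemma~\ref{lem:update} and close it again. Each round enlarges some $P_j$ with $j\geq1$. So there are at most $wn$ rounds, and every $T_j$ has size at most $w$. In each round there are at most $|H|+w(n+1)$ sources and at most $((n+1)|G|)^2$ choices of $z$, which gives the time bound. The final hypothesis has width at most $w$ and is accurate by Lemma~\ref{lem:sound}.
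\end{proof}

\section{Restrictions Simplify Partial Programs of Width Two}\label{sec:prg}

This section supplies the set $G$ for $w=4$.

\begin{proposition}\label{prop:prg}
There is an explicit PRG that $\delta$-fools partial programs of length $n$ and width two, with seed length $O(\log(n/\delta)(\log\log(n/\delta))^3)$.
\end{proposition}

We use the method of iterated restrictions~\cite{AW,GMRTV,MRT}. As in the work of Doron, Hatami and Hoza~\cite{DHH}, an auxiliary generator ensures that the restricted function simplifies.

We need three known tools. A distribution on $\zo^n$ is \textbf{$\eta$-biased} if every nonconstant Fourier character has expectation at most $\eta$ in absolute value. Such distributions can be sampled explicitly with $O(\log(n/\eta))$ bits, and $\gamma$-almost $k$-wise independent distributions with $O(k+\log(n/\gamma))$ bits~\cite{NN}. Both properties are preserved when a fixed string is added modulo two.

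The second tool is one round of the small-bias generator of Forbes and Kelley, with the Fourier bound of Chattopadhyay, Hatami, Reingold and Tal substituted into its analysis. Here $+$ and $\wedge$ denote bitwise XOR and AND.

\begin{lemma}[\cite{FK,CHRT}]\label{lem:FK}
For $\ell\geq\log n$ there are $k=O(\ell)$, $\gamma=2^{-O(\ell)}$ and $\eta=2^{-O(\ell\log\ell)}$ with the following property. If $A$ is $\eta$-biased, $T$ is $\gamma$-almost $k$-wise independent, and $A,T,U$ are independent, then every program $B$ of length $n$ and width three satisfies
$|\E[B(A+T\wedge U)]-\E[B]|\leq2^{-\ell}$.
\end{lemma}

\begin{lemma}[Lee~\cite{Lee}]\label{lem:Lee}
There is an explicit PRG with $N$ output bits that $\eta$-fools every product of $\{-1,1\}$-valued functions on disjoint sets of at most $b$ coordinates each. The sets may be arbitrary. Its seed length is $O((b+\log(N/\eta))(\log b+\log\log(N/\eta))^2)$.
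\end{lemma}

We now describe the structure of a partial program $g$ of width two and length $n'\leq n$. Assume that $g$ accepts some input, and delete every state that lies on no accepting path. We call the result \textbf{trim}. In a trim program, every state after layer $0$ has an incoming edge, every state before layer $n'$ has an outgoing edge, and every state in layer $n'$ accepts.

\begin{definition}
In a trim program, $v\in V_i$ \textbf{continues} $u\in V_{i-1}$ if $|V_{i-1}|=2$ and all edges into $v$ come from $u$. A state that continues no state is a \textbf{head}. A \textbf{chain} is a maximal sequence $u_s,\ldots,u_t$, with $u_i\in V_i$, in which each state after the first continues its predecessor.
\end{definition}

No state is continued by two states, since the other state in its layer would then have no outgoing edge. Thus the chains partition the states. A computation can enter a chain only at its head. Moreover, a head in layer $s\geq1$ receives an edge from \emph{every} state of layer $s-1$.

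Step $i+1$ is a \textbf{test} of the chain $u_s,\ldots,u_t$ in either of the following cases.
\begin{itemize}
\item We have $s\leq i<t$, and exactly one edge goes from $u_i$ to $u_{i+1}$.
\item We have $i=t<n'$, and exactly one edge leaves $u_t$.
\end{itemize}
An input $x$ passes the test if $x_{i+1}$ is the label of that edge. The test is \textbf{fatal} if the other edge from $u_i$ is missing. Every missing edge corresponds to a fatal test.

Let $\mathcal C$ be the set of chains that have a fatal test, so $|\mathcal C|\leq2n$. For $C\in\mathcal C$, let $d_C$ be the number of tests before its first fatal test, and put
\[
\lambda(g)=\sum_{C\in\mathcal C}2^{-d_C}.
\]
Let $F_C(x)$ indicate that $x$ fails some test of $C$ and that the first test it fails is fatal. Complete $g$ to a program $\bar g$ of width two by filling in the missing edges arbitrarily. Let $S_C(x)$ indicate that $\bar g$ visits the head of $C$ on input $x$.

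\begin{lemma}\label{lem:chains}
Let $g$ be a trim program of width two.
\begin{enumerate}
\item $g=\prod_{C\in\mathcal C}(1-S_CF_C)$.
\item The set $\mathcal C$ can be split into four classes so that, within a class, different chains use disjoint sets of variables in the tests before their first fatal tests.
\item $\E[g]\leq\exp(-\lambda(g)/16)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $g$ rejects, its computation meets a missing edge at a state of some chain $C$. It entered $C$ at the head and passed all earlier tests, so $S_CF_C=1$. Conversely, if $S_CF_C=1$, then $\bar g$ follows $C$ until it uses an edge that is missing from $g$. So $g$ rejects at that step or earlier. This proves the first item.

For a chain $C\in\mathcal C$ with head in layer $s$, let $I_C$ be the interval of steps from $\max\{s,1\}$ through its first fatal test. If $j\in I_C$, then $C$ contains a state in layer $j-1$ or $j$. Each step therefore lies in at most four of these intervals. Coloring greedily by left endpoint splits them into four classes of pairwise disjoint intervals, which proves the second item.

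Condition on any input prefix that survives up to the beginning of $I_C$. The computation visits the head of $C$ with probability at least $1/2$. It then passes $d_C$ tests and fails the next one with probability $2^{-d_C-1}$. Some class has $\sum_C2^{-d_C}\geq\lambda(g)/4$. Taking the product over that class,
\[
\E[g]\leq\prod_C(1-2^{-d_C-2})\leq\exp(-\lambda(g)/16).\qedhere
\]
\end{proof}

The factors in the first item have a simple form. An \textbf{affine decision list} consists of literals $a_1,\ldots,a_r$ on distinct variables and $\F_2$-affine functions $\alpha_1,\ldots,\alpha_{r+1}$. It outputs $\alpha_i(x)$ if $a_i$ is the first false literal, and $\alpha_{r+1}(x)$ if all are true. This class is closed under fixing and negating variables, and it contains each $F_C$.

It also contains each $S_C$, by the following standard description of width two (compare~\cite{BTW}). Name the states of each layer by elements of $\F_2$, adding a dummy state where needed. For a fixed input bit, each transition is either constant or a translation. For every step $j$ up to the head at which some bit $\sigma_j$ makes the transition constant, list the literal $[x_j\neq\sigma_j]$, in decreasing order of $j$. Given the first false literal, the state after that step is fixed. Each later step either has its bit fixed or adds an affine function of its bit to the state. So the state in the layer of the head is affine in $x$. If no literal is false, the same argument applies from the start state.

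The next two estimates are proved in Appendix~\ref{app}. In both, $\ell\geq2$ is an integer.

\begin{lemma}\label{lem:lists}
Let $S_1,F_1,\ldots,S_m,F_m$ be affine decision lists. Every $2^{-\ell}(1+\ell^2)^{-m}$-biased distribution fools $\prod_{i=1}^m(1-S_iF_i)$ with error at most $(6m+1)2^{-\ell}$.
\end{lemma}

\begin{lemma}\label{lem:tail}
Let $z_1,\ldots,z_m$ be Boolean functions on disjoint sets of variables with $\sum_i\E[z_i]\leq55\ell$. Suppose that $Z$ fools $\prod_{i\in I}(-1)^{z_i}$ with error $8^{-\ell}$ for every $I\subseteq\{1,\ldots,m\}$. Then $\Pr[\sum_iz_i(Z)\geq224\ell]\leq2\cdot2^{-\ell}$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:prg}]
For an integer $\ell\geq\log n$, we construct a PRG with error $O(\ell2^{-\ell})$ and seed length $O(\ell\log^3\ell)$. Taking $\ell=\lceil2\log(n/\delta)\rceil+O(1)$ then gives the proposition.

\emph{The construction.} Let $R=\lceil\log\ell\rceil$. A string $\rho=(A_1,T_1,\ldots,A_R,T_R)\in\zo^{2Rn}$ defines the map
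\[
\rho(y)=A_1+T_1\wedge\big(A_2+T_2\wedge(\cdots(A_R+T_R\wedge y)\cdots)\big).
\]
If every $T_j$ has a one in position $i$, then $\rho(y)_i$ is $y_i$ or its negation. Otherwise it is a constant, and we say that $\rho$ fixes position $i$.

Let $\rho_0$ consist of $R$ independent pairs $(A,T)$ from Lemma~\ref{lem:FK}. Let $Z$ come from Lemma~\ref{lem:Lee} with $N=2Rn$, $b=2R\ell$ and error $8^{-\ell}$. Let $Y$ be $2^{-\ell}(1+\ell^2)^{-896\ell}$-biased. Draw these independently, set $\rho=\rho_0+Z$, and output $\rho(Y)$. The three seeds have lengths $O(\ell\log^2\ell)$, $O(\ell\log^3\ell)$ and $O(\ell\log\ell)$.

\emph{Programs with small $\lambda$.} Let $g$ be trim, of length at most $n$, with $\lambda(g)\leq18\ell$. Adding a rejecting state makes it a program of width three, and that class is closed under fixing and negating variables. Conditioned on $Z$, the $R$ pairs in $\rho$ are independent and satisfy the hypotheses of Lemma~\ref{lem:FK}. Applying that lemma $R$ times gives
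\begin{equation}\label{eq:preserve}
|\E[g(\rho(U))]-\E[g]|\leq R2^{-\ell}.
\end{equation}

Call $C\in\mathcal C$ \emph{active} if $\rho$ fixes none of its first $d'_C=\min\{d_C,\ell\}$ tests to the failing value. These tests are not fatal, so an inactive chain has $F_C(\rho(y))=0$ for all $y$. If $\rho$ were uniform, each position would be left free with probability $2^{-R}\leq1/\ell$ and otherwise fixed to a uniform bit, independently. Then $C$ would be active with probability
\[
\left(\frac{1+2^{-R}}2\right)^{d'_C}\leq e\,2^{-d'_C}.
\]
These probabilities sum to at most $e(\lambda(g)+2n2^{-\ell})\leq55\ell$.

Now condition on $\rho_0$. Within each class of Lemma~\ref{lem:chains}, the activity indicators depend on disjoint sets of at most $2R\ell$ bits of $Z$. Apply Lemma~\ref{lem:tail} to each class. Except with probability $8\cdot2^{-\ell}$, at most $896\ell$ chains are active.

For such a $\rho$, the function $g(\rho(y))$ is the product of $1-S_C(\rho(y))F_C(\rho(y))$ over the active chains. By Lemma~\ref{lem:lists}, $Y$ fools it with error $O(\ell2^{-\ell})$. Together with~\eqref{eq:preserve}, this bounds the total error by $O(\ell2^{-\ell})$.

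\emph{All other programs.} The zero function is fooled exactly, so let $g$ be trim with $\lambda(g)>18\ell$. Let $g_j$ consist of its first $j$ steps, with every state of layer $j$ accepting. This program is trim and satisfies $g\leq g_j$. The value $\lambda(g_j)$ is the sum of $2^{-d_C}$ over the chains of $g$ whose first fatal test occurs by step $j$. It starts at zero and grows by at most two per step. So some $j$ has $16\ell<\lambda(g_j)\leq18\ell$.

Lemma~\ref{lem:chains} gives $\E[g_j]\leq e^{-\ell}$, and the preceding case then gives $\E[g_j(\rho(Y))]=O(\ell2^{-\ell})$. Since $0\leq g\leq g_j$, both $\E[g]$ and $\E[g(\rho(Y))]$ are $O(\ell2^{-\ell})$.
\end{proof}

\section{Narrow Generators Induce Wider Hitters}\label{sec:hit}

It remains to supply the set $H$.

\begin{proposition}\label{prop:hitter}
Let $w\in\{3,4\}$. Suppose an explicit PRG with seed length $s$ fools partial programs of length $n$ and width $w-2$ with error $\eps/(16n^2)$. Then there is an explicit $\eps$-hitter for programs of length $n$ and width $w$, of size $2^{2s}(n/\eps)^{O(\log(1/\eps))}$.
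\end{proposition}

Doron and Hoza~\cite{DH} obtain hitters for width four from low-error PRGs for all programs of width three. Here we need only partial programs of width two. Our first step adapts the ``sudden death'' reduction of~\cite{GMRTV}. Guessing where the acceptance probability increases, and sharing one seed among the resulting pieces, follow Hoza and Zuckerman~\cite{HZ}.

We start with partial programs that rarely reject.

\begin{lemma}\label{lem:survive}
Let $w\in\{3,4\}$. Let $B$ be a partial program of width $w-1$ and length at most $n$. Suppose that all its final states accept and that it rejects with probability $\kappa\leq1/10$. There is a family of at most $n^2$ partial programs of width $w-2$ such that every list that $1/(3n^2)$-fools the family has a piece accepted by $B$.
\end{lemma}
\begin{proof}
Let $a_i$ be a most likely state of layer $i$ on a uniform input. It is visited with probability $p_i\geq(1-\kappa)/3\geq3/10$. For $i<j$, let $E_{ij}(x)$ indicate that the walk from $a_i$ on $x_{i+1},\ldots,x_j$ avoids $a_{i+1},\ldots,a_{j-1}$ and meets a missing edge at step $j$. This is a partial program of width $w-2$.

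Classify the rejected inputs by the last $a_i$ they visit and the step at which they are rejected. This gives
\[
1-B\leq\sum_{i<j}E_{ij}
\qquad\text{and}\qquad
\sum_{i<j}p_i\,\E[E_{ij}]=\kappa.
\]
Hence $\sum_{i<j}\E[E_{ij}]\leq1/3$. On a list that $1/(3n^2)$-fools every $E_{ij}$, the average of $1-B$ is at most $2/3$.
\end{proof}

\begin{lemma}\label{lem:pieces}
Let $B$ be a program of length $n$ and width $w\in\{3,4\}$ with $\E[B]\geq\eps$. There is a family $\mathcal G_B$ of at most $4n^3$ partial programs of width $w-2$ with the following property. If a list $S$ fools $\mathcal G_B$ with error $\eps/(8n^2)$, then $B$ accepts a concatenation of $O(\log(1/\eps))$ pieces of $S\cup\{0^n,1^n\}$.
\end{lemma}
\begin{proof}
We build the accepted string and collect the members of $\mathcal G_B$ as they are needed. We may assume that $B$ has a rejecting final state. Let $q(v)$ be the acceptance probability from state $v$. The minimum $m_i$ of $q$ over layer $i$ is nonincreasing in $i$, and the maximum is nondecreasing.

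\emph{Removing one state per layer.} The quantity $\min\{m_i,\eps/2\}$ falls from $\eps/2$ to $0$. So there is a $t$ such that
\[
\theta:=m_{t+1}\leq\eps/2
\qquad\text{and}\qquad
m_t-\theta\geq\eps/(2n).
\]
In layers after $t$, call a state \emph{low} if $q\leq\theta$ and \emph{high} if $q\geq\eps$. Every such layer contains a state of each kind, and every final state is low or high.

Let $u$ be the state reached by $0^t$. Walk randomly from $u$ until the first low or high state. Since $q$ is a martingale along the walk, the state at which we stop is high with probability at least $q(u)-\theta\geq\eps/(2n)$. Fixing the stopping layer gives a corridor of width $w-2$ that is traversed with probability at least $\eps/(2n^2)$. Put it in $\mathcal G_B$. Then a piece of $S$ takes us from $u$ to a high state.

Delete the low states, leaving at most $w-1$ states in each layer after $t$. Let $q'$ denote the acceptance probabilities after this deletion. From any state, the probability of visiting a low state and then accepting in $B$ is at most $\theta$. Thus $q'\geq q-\theta$, and our current state has $q'\geq\eps/2$. Let $M_i$ be the maximum of $q'$ in layer $i$, and call a state \emph{best} if it attains this maximum. The sequence $M_i$ is nondecreasing, and it is at least $\eps/2$ from the current layer onward.

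We now repeat three moves, starting each round at a state with $q'\geq\eps/4$.

\emph{Move 1: reach a best state.} If the current state is best, do nothing. Otherwise, a random walk reaches a best state with probability at least $\eps/4$, since accepting states are best. Before it first does so, it has at most $w-2$ available states per layer. So some corridor of width $w-2$ leads to a best state with probability at least $\eps/(4n)$. Put this corridor in $\mathcal G_B$, and traverse it with a piece of $S$.

\emph{Move 2: cross an interval on which $M$ is nearly constant.} Suppose we are at a best state in layer $i$. Let $j\geq i$ be the last layer with $M_j\leq1.05M_i$. Form a partial program that starts at our state and ends at layer $j$, by deleting the states with $q'<M_i/2$ and letting all remaining states of layer $j$ accept. Its rejection probability $\kappa$ satisfies
\[
M_i\leq\kappa M_i/2+(1-\kappa)\cdot1.05M_i,
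\]
so $\kappa\leq1/11$. Put the family from Lemma~\ref{lem:survive} in $\mathcal G_B$. Then a piece of $S$ takes us to a state of layer $j$ with $q'\geq M_i/2\geq\eps/4$. If $j=n$, this state accepts and we are done.

\emph{Move 3: take one step.} If $j<n$, read a bit that does not decrease $q'$. This bit is a piece of $0^n$ or $1^n$.

Between consecutive applications of Move 2, the value $M_i$ grows by a factor greater than $1.05$. So there are $O(\log(1/\eps))$ rounds. The programs needed in a move depend only on $B$ and the current state. Including them for every possible current state gives a family, independent of $S$, of size at most $1+3n(1+n^2)\leq4n^3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hitter}]
Let $\delta=\eps/(16n^2)$ and $K=\lceil2n^3/\delta^2\rceil$. Pad the seed of the given generator $\Gamma$ to length $s'=\max\{s,\lceil\log K\rceil\}$, and identify seeds with elements of $\F_{2^{s'}}$. Fix distinct field elements $\xi_1,\ldots,\xi_K$. For each pair of field elements $a,b$, form the list
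\[
S_{a,b}=\big(\Gamma(a+b\xi_i)\big)_{i=1}^K.
\]
Let $H$ contain, for every $a$ and $b$, all $n$-bit concatenations of as many pieces of $S_{a,b}\cup\{0^n,1^n\}$ as Lemma~\ref{lem:pieces} allows. Then $H$ is explicit, and its size is at most
\[
2^{2s'}\big((n+1)(K+2)\big)^{O(\log(1/\eps))}=2^{2s}(n/\eps)^{O(\log(1/\eps))}.
\]

Fix $B$ with $\E[B]\geq\eps$. For uniform $a$ and $b$, the entries of $S_{a,b}$ are pairwise independent outputs of $\Gamma$. By Chebyshev's inequality, the average of a given member of $\mathcal G_B$ over $S_{a,b}$ differs from its average over $\Gamma$ by more than $\delta$ with probability at most $1/(4K\delta^2)$. The union bound over $\mathcal G_B$ is at most $1/2$. Hence some $S_{a,b}$ fools $\mathcal G_B$ with error $2\delta=\eps/(8n^2)$, and Lemma~\ref{lem:pieces} shows that $B$ accepts a member of $H$.
\end{proof}

\section{Putting the Pieces Together}\label{sec:together}

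We now have both inputs to the reduction, and only need to choose parameters.

\mainthm*
\begin{proof}
For $w\in\{3,4\}$ we have $\lfloor(w-1)^2/4\rfloor=w-2$. Let $G$ be an explicit PRG with seed length $s$ that fools partial programs of width $w-2$ with error $\eps/(32n^3)$. Its error is smaller than $\eps/(2wn^3)$, so its outputs form the second hitter required by Theorem~\ref{thm:reduction}. Proposition~\ref{prop:hitter}, applied with threshold $\eps/2$, turns $G$ into the first hitter $H$. Theorem~\ref{thm:reduction} then finds $h$ in time
\[
\exp\big(O(s+L\log(1/\eps))\big).
\]
We compute $\E[h]$ by dynamic programming and return it. The error is at most $\Pr[h(U)\neq f(U)]\leq\eps$.

For $w=4$, Proposition~\ref{prop:prg} gives $s=O(L\log^3L)$, which proves the first item.

For $w=3$, a partial program of width one is either zero or a conjunction of literals. Its Fourier coefficients have absolute sum at most one. So a small-bias space gives $s=O(L)$, and the running time is $\exp(O(L\log(1/\eps)))$.

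For the other bound at width three, we keep this $G$ and change $H$. Let $S$ be the PRG of Proposition~\ref{prop:prg} with error $\eps/(32n^3)$. Let $H$ consist of all $n$-bit strings formed from a run of zeros followed by two pieces of $S$. Suppose $B$ has width three and $\E[B]\geq\eps/2$. If it has no rejecting state, it accepts $0^n$. Otherwise, the first step in the proof of Lemma~\ref{lem:pieces}, with threshold $\eps/2$, reaches a state with $q'\geq\eps/4$ using zeros and one piece. Once the low states are deleted, the rest of $B$ is a partial program of width two, so one more piece reaches acceptance. Thus $H$ is an $(\eps/2)$-hitter of size $\exp(O(L\log^3L))$, and Theorem~\ref{thm:reduction} gives the remaining bound.
\end{proof}

\appendix

\section{Two Estimates for the Generator}\label{app}

For a real function $F$ on the cube, let $\|F\|$ be the sum of the absolute values of its Fourier coefficients. This norm is submultiplicative, and an $\eta$-biased distribution fools $F$ with error at most $\eta\|F\|$. Conjunctions of literals and $\zo$-valued affine functions have norm at most one.

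\begin{proof}[Proof of Lemma~\ref{lem:lists}]
Truncate each list that has at least $\ell$ literals, so that it outputs zero when its first $\ell$ literals are all true. Every list is now a sum of at most $\ell$ products of a conjunction and an affine function, and so has norm at most $\ell$. The product in the lemma, formed from the truncated lists, has norm at most $(1+\ell^2)^m$. It is therefore fooled with error $2^{-\ell}$.

The original and truncated products are both Boolean. They agree unless one of at most $2m$ conjunctions of $\ell$ literals is true. Each such conjunction has probability $2^{-\ell}$ under the uniform distribution and at most $2\cdot2^{-\ell}$ under the biased one. The total error is at most $(1+2m+4m)2^{-\ell}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tail}]
Put $N=\sum_iz_i$, $k=224\ell$ and
\[
\Phi=\big(1-(1-1/k)^N\big)^\ell.
\]
We have
\[
(1-1/k)^N=\prod_i\left(1-\frac1{2k}+\frac{(-1)^{z_i}}{2k}\right),
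\]
which is a convex combination of the functions $\prod_{i\in I}(-1)^{z_i}$. These functions are closed under multiplication. So $\Phi$ is a linear combination of them whose coefficients have absolute sum at most $2^\ell$, and $Z$ fools $\Phi$ with error $4^{-\ell}$.

Under the uniform distribution the $z_i$ are independent, and $\E[N^\ell]\leq(\E[N]+\ell)^\ell$. To see this, expand $N^\ell$ and sum over one index at a time. A repeated index has at most $\ell$ choices, and new indices contribute at most $\E[N]$ in total. Since $0\leq\Phi\leq(N/k)^\ell$, we get
\[
\E[\Phi(Z)]\leq(56\ell/k)^\ell+4^{-\ell}=2\cdot4^{-\ell}.
\]
Finally, $N\geq k$ implies $\Phi\geq(1-1/e)^\ell\geq2^{-\ell}$. Markov's inequality gives the claim.
\end{proof}

\end{document}
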